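\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theoremA}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ot}{\otimes}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\kos}{/\!\!/}
\newcommand{\msc}[1]{\mathscr{#1}}
\newcommand{\mfk}[1]{\mathfrak{#1}}
\newcommand{\dG}{\check{G}}
\newcommand{\dT}{\check{T}}
\newcommand{\dg}{\check{\mathfrak{g}}}
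\newcommand{\D}{\mathsf{D}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\O}{\mathscr{O}}

\title[Supports and thick ideals for quantum groups]{Supports and thick ideals for quantum groups at arbitrary roots of $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite-dimensional representations of the quantum group $G_q$, for any semisimple $G$ and any root of unity $q$ in characteristic $0$. Negron proved that the small quantum group detects projectivity. We prove that it detects all thick tensor ideals: $W$ generates $V$ exactly when the support variety of $W$ contains that of $V$. Supports satisfy the tensor product property, and projectivity can be tested on one root vector in each almost-simple factor. We also classify thick ideals for the small quantum group itself, in all types and at all orders. At large odd order its Balmer spectrum is the projectivized nilpotent cone, as expected by Negron and Pevtsova.
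\end{abstract}

\maketitle

\section{Introduction}

Fix a semisimple group $G$ over an algebraically closed field $k$ of characteristic $0$, and a root of unity $q$ of any order. Negron \cite{N1} showed that the category $\rep(G_q)$ of finite-dimensional quantum group representations is Frobenius, and that restriction to the small quantum group detects projectivity. So there is a stable category $\stab(G_q)$, and the small quantum group tells us which objects vanish in it. We show that it also tells us which objects can be built from which others by tensor products, cones and summands.

For a root $\gamma$ put $l_\gamma=\operatorname{ord}q(\gamma,\gamma)$. Let $\dG$ be the adjoint group with roots $l_\gamma\gamma$, and let $\N\subseteq\dg$ be its nilpotent cone. Using cohomology over the small quantum group we attach to each $V$ a closed $\dG$-stable subset $\supp(V)\subseteq\N$. Put $\N_q=\supp(\1)$.

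\begin{theoremA}[\ref{thm:big}]
Let $G$ and $q$ be arbitrary, and let $V,W$ be nonzero objects of $\rep(G_q)$.
\begin{enumerate}
\item $V$ lies in the thick ideal of $\stab(G_q)$ generated by $W$ if and only if $\supp(V)\subseteq\supp(W)$.
\item $\supp(V\ot W)=\supp(V)\cap\supp(W)$.
\item Support gives a bijection between thick ideals in $\stab(G_q)$ and nonempty closed $\dG$-stable subsets of $\N_q$.
\end{enumerate}
\end{theoremA}

The projectivity test of \cite{N1}, for finite-dimensional representations, is the case of (1) in which $W$ is projective. We can also run that test on a much smaller algebra.

\begin{theoremA}[\ref{thm:rankone}]
In each almost-simple factor of $G$ choose one simple root $\alpha$ for which $l_\alpha\alpha$ is a long root of $\dG$. An object of $\rep(G_q)$ is projective if and only if it is free over $k[F_\alpha]/(F_\alpha^{l_\alpha})$ for each chosen $\alpha$ with $l_\alpha>1$.
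\end{theoremA}

Both statements come from a classification for the small quantum group, which covers modules that do not lift to $G_q$. Let $u_q$ be the quasitriangular quasi-Hopf algebra of \cite{N2}, whose representations are the fiber of $\Rep(G_q)$ over its Tannakian center.

\begin{theoremA}[\ref{thm:uq}]
Let $G$ and $q$ be arbitrary. Cohomological support for $u_q$ has the tensor product property and classifies thick ideals in $\stab(u_q)$. Hence the Balmer spectrum of $\stab(u_q)$ is $\operatorname{Proj}\Ext^{\rm ev}_{u_q}(k,k)$.
\end{theoremA}

At odd orders above the Coxeter number $h$ (and prime to $3$ in type $G_2$) this space is $\mathbb P(\N)$, by Ginzburg and Kumar \cite{GK}. This is the answer expected by Negron and Pevtsova \cite{NP3}, who proved it in type $A_1$ and over a dense open set in type $A$. To our knowledge the remaining cases were open. For the big quantum group, versions of the first two theorems at suitable odd orders appear in \cite{BKN} and \cite{Dru}. Section \ref{sect:history} gives a fuller comparison.

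We prove that $\N_q=\N$ whenever all $l_\gamma\geq h$ (Proposition \ref{prop:full}). At smaller orders the theorems above hold as stated, but we do not identify the subvariety $\N_q$. We also do not classify localizing ideals of infinite-dimensional representations.

\subsection{The method}

Negron and Pevtsova analyze the small quantum Borel through hypersurfaces in the De Concini--Kac algebra. Their argument needs a $q$-regular sequence, which confines it to type $A$. We replace that sequence with a generation theorem: the base point of the quantum flag variety can be built equivariantly from line bundles (Theorem \ref{thm:gen}). The proof is a short induction with Demazure functors. The $R$-matrix turns this into a statement about bimodules, which settles the Borel. We then pass to the whole small quantum group using a $\dG$-equivariant cohomology class, obtained by deforming $q$.

\setcounter{tocdepth}{1}
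\tableofcontents

\section{Preliminaries on supports and ideals}

\subsection{Thick ideals}

Let $\msc C$ be a braided tensor category with enough projectives, whose objects have finite length. In $\D^b(\msc C)$ we write $\thick(-)$ for a generated thick subcategory and $\langle-\rangle$ for a generated thick ideal.

Any nonzero ideal contains all projectives. Indeed, tensoring a nonzero complex with a nonzero projective gives a nonzero sum of shifted projectives, and one nonzero projective generates the rest. So nonzero ideals in $\D^b(\msc C)$ correspond to ideals in the stable category. The next lemma is standard (cf.\ \cite{Bal}).

\begin{lemma}\label{lem:nil}
Let $\phi:Y\to\1$ be the fiber of the coevaluation $\1\to W\ot W^*$. Then $V\in\langle W\rangle$ if and only if $\phi^{\ot n}\ot V=0$ for some $n$. Morphism spaces in $\D^b(\msc C)/\langle W\rangle$ have countable dimension.
\end{lemma}

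\begin{proof}
The objects killed by a tensor power of $\phi$ form a thick ideal. It contains $W$, since $W\to W\ot W^*\ot W$ splits. Conversely, if $\phi^{\ot n}\ot V=0$ then $V$ is a summand of $\operatorname{cone}(\phi^{\ot n})\ot V\in\langle W\rangle$.

It follows that if $V''\to V$ has cone in $\langle W\rangle$, then $\phi^{\ot n}\ot V$ factors through $V''$ for large $n$. So each map $V\to V'$ in the quotient is represented in one of the finite-dimensional spaces $\Hom(Y^{\ot n}\ot V,V')$.
\end{proof}

\subsection{Supports}

Let $R$ be a finitely generated commutative algebra, connected and graded in even degrees, which acts centrally on the bounded derived category of a finite-dimensional algebra. Let $\bk$ be the sum of the simple modules. For homogeneous $s\in R$ of positive degree, let $V\kos s$ be the cone of $s:V[-\deg s]\to V$. The long exact sequence and graded Nakayama give the following (cf.\ \cite{BIK}).
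\begin{enumerate}
\item[(S1)] If $\Ext^*(V\kos s,W)$ is finite over $R$ then so is $\Ext^*(V,W)$, and the support of the former is $\Supp\Ext^*(V,W)\cap\{s=0\}$.
\end{enumerate}
When all $\Ext^*(V,W)$ are finite over $R$, put $\supp(V)=\Supp\Ext^*(V,V)\subseteq\operatorname{Spec}R$.
\begin{enumerate}
\item[(S2)] $\supp(V)=\Supp\Ext^*(V,\bk)$, and this set contains the supports of all $\Ext^*(V,W)$ and $\Ext^*(W,V)$. It lies in $\{0\}$ exactly when $V$ is perfect.
\item[(S3)] If $s$ vanishes on $\supp(V)$, then $s$ is nilpotent on $V$ and $V\in\thick(V\kos s)$.
\end{enumerate}

\subsection{Reduction to closed points}

Suppose now that $\msc C$ is finite, that $R$ acts through a map to $\Ext^*(\1,\1)$, and that all $\Ext^*(V,W)$ are finite over $R$. Then $V\kos s=(\1\kos s)\ot V$, and the objects supported in a given cone form an ideal. Each nonempty closed cone $y\subseteq\supp(\1)$ is the support of a Koszul object $K_y=\bigotimes_i\1\kos s_i$. By a \emph{ray} we mean an irreducible closed cone of dimension one.

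\begin{proposition}\label{prop:rays}
Let $k$ be uncountable. Suppose that, for every $W$ and every ray $y\subseteq\supp(W)$, the ideal $\langle W\rangle$ contains all objects supported in $y$. Then for all $V$ and $W$ in $\D^b(\msc C)$,
\begin{equation}\label{eq:class}
\begin{gathered}
V\in\langle W\rangle\iff\supp(V)\subseteq\supp(W),\\
\supp(V\ot W)=\supp(V)\cap\supp(W).
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\supp(V)\subseteq\supp(W)$, but that $V$ is nonzero in $\msc T=\D^b(\msc C)/\langle W\rangle$. Among sequences $s_1,\dots,s_m$ for which $V'=V\kos s_1\cdots\kos s_m$ is nonzero in $\msc T$, choose one which generates a maximal such ideal $\mfk p$. Homogeneous elements of $\mfk p$ are nilpotent on $V'$. By maximality all other homogeneous elements are invertible on $V'$ in $\msc T$. So $\mfk p$ is prime.

If $\dim R/\mfk p\leq1$, then $V'$ is perfect or is supported on a ray in $\supp(W)$. In both cases $V'\in\langle W\rangle$, a contradiction. Otherwise $\End_{\msc T}(V')$ is a nonzero algebra over the local ring of $\operatorname{Proj}R$ at $\mfk p$. The residue field is transcendental over $k$, so it has uncountable dimension. This contradicts Lemma \ref{lem:nil}, and proves the first claim.

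If a ray $y$ lies in both supports, then $K_y\in\langle V\rangle\cap\langle W\rangle$, so $K_y\ot K_y\in\langle V\ot W\rangle$. By (S1) the object $K_y\ot K_y$ has support $y$. This gives the second claim.
\end{proof}

Supports and the criterion of Lemma \ref{lem:nil} are compatible with extension of scalars. \emph{We therefore assume from now on that $k$ is uncountable.}

\section{Quantum group basics}

\subsection{Data}

We follow the conventions of \cite{N1}. Thus $Q\subseteq X\subseteq P$ are the root, character and weight lattices, $\Delta\subseteq\Phi^+$ are the simple and positive roots, and $q$ is a torsion symmetric bicharacter on $P$ which exponentiates the Killing form. The category $\Rep(G_q)$ consists of integrable $X$-graded modules for Lusztig's divided power algebra $U_q$, in which $F_\alpha$ has coproduct $F_\alpha\ot K_\alpha^{-1}+1\ot F_\alpha$. We write $B$ for the negative Borel and $B^+$ for the positive one.
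\begin{center}\emph{Until Section \ref{sect:big} the group $G$ is simply-connected.}\end{center}

Fix a reduced word for $w_0$. For $n:\Phi^+\to\mathbb Z_{\geq0}$ let $E^{(n)}$ and $F^{(n)}$ be the PBW monomials in divided powers of root vectors, ordered as in \cite[8.29]{Jan}. Call $n$ \emph{restricted} if all $n_\gamma<l_\gamma$, and \emph{divisible} if all $l_\gamma\mid n_\gamma$. The restricted monomials span the subalgebras $\mfk u^\pm$ of the small quantum group \cite[\S6.1]{N1}. We let $\Rep(\dot{\mfk u}_q)$ denote the category of $P$-graded modules for the small quantum group.

\subsection{Frobenius and the small quantum group}\label{sect:frob}

Put $\check\gamma=l_\gamma\gamma$, and let $L$ be the lattice spanned by these weights. The definition of $l_\gamma$ gives
\[
q(\nu,\lambda)^2=1\quad\text{and}\quad q(\nu,\nu)=1\qquad(\nu\in L,\ \lambda\in P).
\]
By \cite{N2}, a twist of quantum Frobenius embeds $\Rep(\dG)$ symmetrically in the M\"uger center of $\Rep(G_q)$, with $L$-graded image. For weight reasons $F^{(n)}$ kills this image unless $n$ is divisible. The operator $F_\gamma^{(l_\gamma)}$ is nonzero on $\dg$, as braid operators conjugate it to the case of a simple root.

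Let $\msc U$ be the category of finitely generated $\O(\dG)$-modules in $\Rep(G_q)$. It is braided, and $\dG$ acts on it by braided autoequivalences \cite{AG,N2}. We suppress the free module functor $\rep(G_q)\to\msc U$ from the notation. It sends each $\dG$-representation to its underlying vector space, and
\begin{equation}\label{eq:inv}
\Ext^*_{G_q}(V,W)=\Ext^*_{\msc U}(V,W)^{\dG}.
\end{equation}

The right adjoint to $\Rep(G_q)\to\Rep(\dot{\mfk u}_q)$ is exact and $\Rep(G_q)$-linear \cite[\S10.2]{N1}. It is faithful, because by \cite[\S8]{N1} each simple $\dot{\mfk u}_q$-module is a summand in the restriction of a $G_q$-module. By normality \cite[\S7.1]{N1} it sends $\O(\dT)$ to $\O(\dG)$. So Barr--Beck identifies $\msc U$ with the finite tensor category of finitely generated $\O(\dT)$-modules in $\Rep(\dot{\mfk u}_q)$. Here $\O(\dT)$ has a basis of units $t_\nu$ of degrees $\nu\in L$, with $t_\nu t_{\nu'}=q(\nu,\nu')t_{\nu'}t_\nu$.

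Let $\msc B$ be the analogous tensor category for the negative Borel. Its objects are finitely generated $P$-graded modules with commuting actions of $\mfk u^-$ and $\O(\dT)$. For $\sigma\in P$ put $W(\sigma)=W\ot k_\sigma$. This shifts degrees by $\sigma$, and multiplies the action of a homogeneous $a\in\mfk u^-$ by $q(\sigma,\deg a)$. The simple objects are the $\1(\sigma)$ for $\sigma\in P/L$. Restriction $\res:\msc U\to\msc B$ has an exact left adjoint $\ind$, and
\begin{equation}\label{eq:proj}
\ind(\res W(\sigma))\cong W\ot\ind(\1(\sigma)).
\end{equation}

\subsection{The De Concini--Kac algebra}

At a generic parameter $v$ put $\bar F_\gamma=(v_\gamma-v_\gamma^{-1})F_\gamma$. The ordered monomials in these elements are
\begin{equation}\label{eq:bar}
\bar F^n=\Big(\prod_\gamma\prod_{j=1}^{n_\gamma}(v_\gamma^j-v_\gamma^{-j})\Big)F^{(n)}.
\end{equation}
The Drinfeld pairing embeds $U_v^-$, as an algebra, in the right $T$-invariant functions on $U_v^{\geq0}$. Up to units of $\mathbb Z[v^{\pm1}]$, it makes the $\bar F^n$ dual to the $E^{(n)}$ \cite[6.12, 6.13, 8.29, 8.30]{Jan}. So the $\bar F^n$ span a $\mathbb Z[v^{\pm1}]$-algebra. Its specialization $A$ at $q$ is the algebra of right $T$-invariants in $\O(B_q^+)$.

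By the Levendorskii--Soibelman relations \cite[\S9.3]{DP}, $A$ is an iterated Ore extension of $k$ in the variables $\bar F_\gamma$. Hence it is noetherian of finite global dimension. By \eqref{eq:bar} there is a surjection $A\to\mfk u^-$, whose kernel is spanned by the non-restricted monomials. Let $Z\subseteq A$ be the span of the divisible monomials.

\subsection{Demazure functors}\label{sect:dem}

For $I\subseteq\Delta$ let $D_I$ be derived induction from $B_q$ to the parabolic $P_{I,q}$, followed by restriction. This is an endofunctor of $\D^+(\Rep B_q)$, with a counit $D_I\to\mathrm{id}$. It satisfies the tensor identity and commutes with filtered colimits. We only use $I=\{\alpha\}$ and $I=\Delta$. For a reduced word $\mathbf w=(\alpha_1,\dots,\alpha_m)$ put $D_{\mathbf w}=D_{\alpha_1}\cdots D_{\alpha_m}$. We need three known facts, valid at any $q$.
\begin{enumerate}
\item[(D1)] The complex $D_\alpha k_\lambda$ has finite-dimensional cohomology. If $\langle\lambda,\alpha^\vee\rangle$ is $0$, $-1$ or $-2$, it is $k_\lambda$, $0$ or $k_{\lambda+\alpha}[-1]$ respectively \cite{APW,And}.
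\item[(D2)] For dominant $\lambda$, the complex $D_\Delta k_\lambda$ is the dual Weyl module, in degree $0$ \cite{RH,Woo}.
\item[(D3)] For dominant $\lambda$, the complex $D_{\mathbf w}k_\lambda$ is the contravariant dual of the Demazure module $V_w(\lambda)$, in degree $0$ \cite[\S\S3, 5]{RH}. In particular it depends only on $w$, and is the dual Weyl module when $w=w_0$.
\end{enumerate}
Ryom-Hansen states (D3) in positive characteristic, but the filtrations he uses are built over $\mathbb Z[v^{\pm1}]$ and specialize to any field. For $s_\alpha w>w$ they filter $V_{s_\alpha w}(\lambda)/V_w(\lambda)$ by rank one Weyl modules modulo their highest weight lines, and $D_\alpha$ kills the duals of these.

Call $M$ \emph{$I$-extendable} if $D_IM\to M$ is an isomorphism. As $D_Ik=k$, this says that $M$ is restricted from $P_{I,q}$.

\begin{lemma}\label{lem:descent}
For any $M$, the complex $D_{\mathbf w}M$ is $\alpha$-extendable if $s_\alpha w<w$, and $\Delta$-extendable if $w=w_0$.
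\end{lemma}

\begin{proof}
If $s_\alpha w<w$ then some reduced word for $w$ begins with $\alpha$. So (D3) and the tensor identity give both claims for $M=V\ot k_\lambda$, with $V$ a $G_q$-module and $\lambda$ dominant.

The Weyl module $V(\lambda)$ agrees with $U_q^-$ to any given depth once $\lambda$ is large. So the injective hull of $k_\mu$ is a directed union of modules $V(\lambda)^*\ot k_{\lambda+\mu}$, and the claims hold for injectives. All functors involved preserve $\D^{\geq n}$, so truncating an injective resolution gives the general case.
\end{proof}

\section{Generation by line bundles}

\subsection{Equivariant sheaves on $G_q$}

Put $H=\O(G_q)$ and $C=\O(B_q)$. Let $\msc H$ be the category of left $H$-modules in the monoidal category of $C$-bicomodules. One can think of its objects as $B\times B$-equivariant sheaves on $G$. Both $H$ and $C$ lie in $\msc H$. We may twist an object by a one-dimensional bicomodule $k_{\mu,\lambda}$, and we write $k_\lambda$ for $k_{0,\lambda}$.

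\begin{theorem}\label{thm:gen}
In $\D^+(\msc H)$ we have $C\in\thick(H\ot k_{\mu,\lambda}:\mu,\lambda\in P)$.
\end{theorem}

Below, induction and cohomology are taken for the right coaction. The functor $-\square_C\O(P_{I,q})$, with the diagonal $H$-action, is right adjoint to restriction on these categories of Hopf modules. Each $M$ in $\msc H$ embeds in $M\ot C$, so injectives in $\msc H$ are injective as right comodules. Hence the $D_I$ lift to $\D^+(\msc H)$. The tensor identity and Lemma \ref{lem:descent} remain true there, since they say that certain natural maps are isomorphisms.

\subsection{A rank one lemma}

\begin{lemma}\label{lem:fiber}
If $\langle\lambda,\alpha^\vee\rangle=-1$, the fiber of $D_\alpha M\to M$ is $D_\alpha(M\ot k_\lambda)\ot k_{-\lambda-\alpha}$.
\end{lemma}

\begin{proof}
First suppose that $D_\alpha N=D_\alpha(N\ot k_\lambda)=0$. Whether $D_\alpha(N\ot k_\mu)$ vanishes depends only on $\langle\mu,\alpha^\vee\rangle$. Tensoring with a two-dimensional $P_{\alpha,q}$-module shows that vanishing at two consecutive integers gives vanishing at all integers. So $H^*(B_q,N\ot k_\mu)=0$ for all $\mu$. The lowest cohomology of $N$ would then have zero socle, so $N=0$.

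Next suppose only that $D_\alpha(N\ot k_\lambda)=0$. By (D1) and the tensor identity, the previous paragraph applies to the fiber of $D_\alpha N\to N$. So $N$ is $\alpha$-extendable.

Now let $M'$ be the fiber of $D_\alpha M\to M$. Since $D_\alpha M'=0$, we have $M'=N\ot k_\lambda$ with $N$ $\alpha$-extendable. The defining triangle and (D1) give
\[
D_\alpha(M\ot k_\lambda)[-1]\cong D_\alpha(M'\ot k_\lambda)\cong N\ot k_{2\lambda+\alpha}[-1],
\]
which is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}

Put $\msc J=\thick(H\ot k_{\mu,\lambda})$. It is stable under twists, and under each $D_\alpha$ by the tensor identity and (D1).

Call $M$ \emph{finite} if $H^*(B_q,M\ot Y)$ is finite-dimensional for all finite-dimensional $B_q$-modules $Y$. The object $C$ is finite. Twists preserve finiteness. So does $D_\alpha$, since
\[
H^*(B_q,D_\alpha M\ot Y)\cong H^*(B_q,M\ot D_\alpha Y).
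\]

Suppose that $N$ is finite and $\Delta$-extendable. The fundamental theorem of Hopf modules gives $N\cong H\ot Y$ for a complex $Y$ of left $C$-comodules. We have $H^*(Y)=H^*(B_q,N)$, so $Y$ is built from finitely many characters. Hence $N\in\msc J$.

We prove that $D_{\mathbf w}M\in\msc J$ for every finite $M$, by descending induction on the length of $\mathbf w$. The case $w=w_0$ follows from Lemma \ref{lem:descent} and the preceding paragraph. In general put
\[
N=D_{\mathbf w}M\ot k_\theta,\qquad\theta=\sum_{s_\alpha w>w}\omega_\alpha.
\]
We claim that the fiber of $D_\alpha N\to N$ lies in $\msc J$ for every simple $\alpha$.

If $s_\alpha w<w$, then $D_{\mathbf w}M$ is $\alpha$-extendable and $\langle\theta,\alpha^\vee\rangle=0$. So the fiber vanishes. If $s_\alpha w>w$, Lemma \ref{lem:fiber} with $\lambda=-\theta$ identifies the fiber with a twist of $D_\alpha D_{\mathbf w}M$. This lies in $\msc J$ by induction.

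As $\msc J$ is stable under the $D_\alpha$, the fiber of $D_{\mathbf w_0}N\to N$ now lies in $\msc J$. So does $D_{\mathbf w_0}N$, since $N$ is finite. Hence $N\in\msc J$, which completes the induction. Taking the empty word and $M=C$ proves the theorem.\qed

\subsection{Passing to bimodules}

Call a $P$-graded $A$-bimodule \emph{symmetric} if $ya=q(\deg a,\deg y)\,ay$ for all homogeneous $y$ and homogeneous $a\in Z$. A \emph{twisted diagonal} is a bimodule $Ag$ which is free on one homogeneous generator, with
\[
ga=q(\kappa,\deg a)\,ag\quad\text{for some }\kappa\in\deg g+2P.
\]

\begin{proposition}\label{prop:bimod}
The bimodule $A$ and the twisted diagonals are symmetric. In the derived category of symmetric bimodules, the trivial bimodule $k$ lies in the thick subcategory generated by twisted diagonals.
\end{proposition}

\begin{proof}
Choose the $R$-matrix whose second leg lies in the negative Borel. It gives a form $r$ on $H$ which factors through $H\ot C$, and for which $ba=r(a_1,b_1)a_2b_2r^{-1}(a_3,b_3)$. Thus $H$ is a commutative algebra in the Drinfeld center of $C$-bicomodules. So each $M$ in $\msc H$ is functorially an $H$-bimodule in that category, with
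\[
m\cdot a=r(a_1,m_{-1})\,a_2m_0\,r^{-1}(a_3,m_1).
\]
For $H$ and $C$ this is the usual right action. Only the toral part of the $R$-matrix acts on $\Rep(\dG)$. So if $a\in\O(\dG)$ and $m$ have left and right weights $(\nu,\nu')$ and $(\mu,\mu')$, then
\begin{equation}\label{eq:sign}
m\cdot a=q(\nu,\mu)q(\nu',\mu')\,am.
\end{equation}

Fix a regular dominant $\nu_0\in2L$. Let $z\in\O(\dG)$ be the diagonal matrix coefficient of the lowest weight vector in the simple module of lowest weight $-\nu_0$. By \eqref{eq:sign} it acts centrally on every $M$. It is a semi-invariant for the right coaction, and it restricts to the grouplike $e^{-\nu_0}$ on both Borels. Put
\[
\Gamma(M)=M[z^{-1}]^{\operatorname{co}C},
\]
graded by the negative of the left weight. This is a $\Gamma(H)$-bimodule, and
\[
R^i\Gamma(M)=\varinjlim_nH^i(B_q,M\ot k_{n\nu_0}).
\]
By (D2) the objects $H\ot k_{\mu,\lambda}$ are $\Gamma$-acyclic. So is $C$, and $\Gamma(C)=k$.

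The right semi-invariants in $H$ of weight $-\lambda$ are the matrix coefficients of the lowest weight vector in the Weyl module of lowest weight $-\lambda$. That module is a quotient of $U_q^+$, and agrees with it to any given depth for large $\lambda$. Hence, for every $\lambda\in P$, restriction to $B_q^+$ identifies the semi-invariants of weight $-\lambda$ in $H[z^{-1}]$ with $Ae^{-\lambda}\subseteq\O(B_q^+)$.

In particular $\Gamma(H)=A$. Also $\Gamma(H\ot k_{\mu,\lambda})$ is free on a generator of degree $\lambda-\mu$. Moving $a\in A$ past $e^{-\lambda}$ and $k_{\mu,\lambda}$ produces a factor $q(\pm\lambda\pm\mu,\deg a)$. So this bimodule is a twisted diagonal.

Finally, elements of $\O(\dG)[z^{-1}]^{\operatorname{co}C}$ vanish on the non-divisible $E^{(n)}$, and so lie in $Z$. Both spaces have character $\prod_\gamma(1-e^{-\check\gamma})^{-1}$, so they are equal. By \eqref{eq:sign} every $\Gamma(M)$ is therefore symmetric. Twisted diagonals are symmetric because $A$ is and $q^2(P,L)=1$. Now apply $R\Gamma$ to Theorem \ref{thm:gen}.
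\end{proof}

\section{The small quantum Borel}

\subsection{Hypersurfaces}\label{sect:hyp}

Consider $P$-graded modules with commuting actions of $A$ and $\O(\dT)$. The free modules on generators of degrees $\sigma\in P/L$ sum to a projective generator. So these are the modules over an algebra $\Lambda$. By symmetry of $A$, the formulas
\[
z_\gamma(w)=q(\check\gamma,\deg w)\,\bar F_\gamma^{l_\gamma}t_{\check\gamma}\,w
\]
define natural endomorphisms of the identity functor, that is, central elements of $\Lambda$. They commute with the twists $W\mapsto W(\sigma)$. Let $\mfk z$ be their span and put $N=|\Phi^+|$.

The PBW basis shows that $\Lambda$ is finite and free over $\Sym(\mfk z)$, and that $\msc B$ is the category of finite-dimensional modules over $\Lambda_0=\Lambda/(\mfk z)$. Objects of $\msc B$ are perfect over $\Lambda$, because $k$ is perfect over $A$.

Each $\xi\in\mfk z^*$ defines a square-zero extension $\Lambda/(\ker\xi,\mfk z^2)$ of $\Lambda_0$, and hence a degree $2$ Hochschild class. In this way $\Sym(\mfk z^*)$ acts centrally on $\D^b(\msc B)$. Let $\xi_\gamma$ be the basis dual to the $z_\gamma$. We have $\Ext^*_{\msc B}(\1,\bk)=\Ext^*_{\mfk u^-}(k,k)$. Up to a nonzero scalar, the value of $\xi_\gamma$ on $\1$ is the cocycle
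\begin{equation}\label{eq:cocycle}
(a,b)\mapsto\text{the coefficient of $\bar F_\gamma^{l_\gamma}$ in $ab\in A$},
\end{equation}
where $a$ and $b$ run over restricted monomials.

Given $0\neq f\in\mfk z$, choose a basis $z_1,\dots,z_N$ of $\mfk z$ with $z_N=f$, and let $\xi_j$ be the dual basis. Put $\Lambda_j=\Lambda/(z_{j+1},\dots,z_N)$, so that $\Lambda_{N-1}=\Lambda/f$. As $z_j$ is a central nonzerodivisor in $\Lambda_j$, each $V\in\D^b(\msc B)$ sits in a triangle
\begin{equation}\label{eq:tri}
\Lambda_{j-1}\ot^{\rm L}_{\Lambda_j}V\longrightarrow V\overset{\xi_j}\longrightarrow V[2]\quad\text{in }\D(\Lambda_{j-1}).
\end{equation}
The last map is the class of the extension $\Lambda_j/z_j^2$ of $\Lambda_{j-1}$. It agrees with $\xi_j$, since this extension maps to the one which defines $\xi_j$.

\begin{lemma}[{cf.\ \cite{AB,NP1}}]\label{lem:hyp}
All $\Ext^*_{\msc B}(V,W)$ are finite over $\Sym(\mfk z^*)$. The resulting support $\supp_{\msc B}(V)\subseteq\mfk z$ contains $f\neq0$ if and only if $\Ext^*_{\Lambda/f}(V,\bk)$ is infinite-dimensional.
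\end{lemma}

\begin{proof}
Let $\Sym(\mfk z^*)$ act on $E_j=\Ext^*_{\Lambda_j}(V,\bk)$ through $\bk$. The triangle \eqref{eq:tri} gives, up to shifts, exact sequences
\[
0\to E_{j-1}/\xi_jE_{j-1}\to E_j\to\ker(\xi_j|E_{j-1})\to0.
\]
As $E_N$ is finite-dimensional, Nakayama shows that each $E_j$ is finite. Moreover $\Supp E_j=\Supp E_{j-1}\cap\{\xi_j=0\}$, so $\Supp E_{N-1}=\supp_{\msc B}(V)\cap kf$.
\end{proof}

\subsection{Objects supported on a line}

\begin{theorem}\label{thm:borel}
Let $V,W\in\D^b(\msc B)$, with $0\neq f\in\supp_{\msc B}(W)$ and $\supp_{\msc B}(V)\subseteq kf$. Then $V\in\thick(W(\sigma):\sigma\in P)$.
\end{theorem}

\begin{proof}
We first show that $\bk\in\thick(W(\sigma):\sigma\in P)$ in $\D(\Lambda/f)$. Replace $\Lambda/f$ by the quasi-isomorphic dg algebra $\Lambda[\epsilon]$, with $\epsilon$ exterior of degree $-1$ and $d\epsilon=f$. Choose a semifree resolution $\tilde W\to W$ over it.

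For a complex $Y$ of symmetric bimodules put $\Psi(Y)=Y\ot_A\tilde W$. Here $A$ acts on $Y$, while $\epsilon$ and the $t_\nu$ act on $\tilde W$. Symmetry says precisely that $z_\gamma$ acts on this product as $1\ot z_\gamma$. So $\Psi(Y)$ is a dg $\Lambda[\epsilon]$-module. As $\tilde W$ is K-flat over $A$, the functor $\Psi$ descends to derived categories.

For a twisted diagonal with $\deg g=\sigma$, the module $\Psi(Ag)$ is quasi-isomorphic to $W(\sigma)$ with its $A$-action twisted by $q^2(\kappa',\deg a)$, for some $\kappa'\in P$. The operator $w\mapsto q^2(\kappa',\deg w)w$ commutes with the $t_\nu$ and removes this twist. So Proposition \ref{prop:bimod} gives $\Psi(k)\in\thick(W(\sigma):\sigma\in P)$.

The augmentation ideal of $A$ kills $\Psi(k)$. Hence
\[
\Psi(k)=\bigoplus_{\sigma\in P/L}\1(\sigma)\ot M_\sigma
\]
for semifree dg modules $M_\sigma$ over the exterior algebra $k[\epsilon]$. These have finite-dimensional cohomology, since $W$ is perfect over $\Lambda$. Also
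\[
\bigoplus_\sigma\Ext^*_{k[\epsilon]}(M_\sigma,k)=\Ext^*_{\Lambda/f}(W,\bk),
\]
which is infinite-dimensional by Lemma \ref{lem:hyp}.

Koszul duality identifies dg $k[\epsilon]$-modules having finite-dimensional cohomology with perfect dg modules over a polynomial ring $k[\xi]$, contravariantly. It sends $k$ to $k[\xi]$. Each perfect dg $k[\xi]$-module is a sum of shifts of $k[\xi]$ and of torsion modules. So some $M_\sigma$ has a shift of $k$ as a summand. Thus some $\1(\sigma)$ lies in $\thick(W(\sigma):\sigma\in P)$, and by twisting they all do.

It follows that $V\in\thick(W(\sigma):\sigma\in P)$ in $\D(\Lambda/f)$. Put $\Theta_j=\Lambda_0\ot^{\rm L}_{\Lambda_j}-$. Applying $\Theta_{j-1}$ to \eqref{eq:tri} exhibits $\Theta_jV$ as the fiber of $\Theta_{j-1}(\xi_j)$ on $\Theta_{j-1}V$, and likewise for $W$. So $\Theta_{N-1}W(\sigma)\in\thick(W(\sigma))$. For $j<N$ the operator $\xi_j$ is nilpotent on $V$, so $V\in\thick(\Theta_{N-1}V)$. Applying $\Theta_{N-1}$ to the containment in $\D(\Lambda/f)$ finishes the proof.
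\end{proof}

\section{Support for the small quantum group}

\subsection{An equivariant class}

\begin{lemma}\label{lem:eta}
There is a $\dG$-invariant class $\eta\in\Ext^2_{\msc U}(\1,\1)\ot\dg$ whose restriction to $\msc B$ is $\sum_{\gamma\in\Phi^+}\xi_\gamma\ot f_\gamma$, for nonzero root vectors $f_\gamma\in\dg_{-\check\gamma}$. The analogous formula holds over the positive Borel.
\end{lemma}

\begin{proof}
Multiply the scalar parameter of each almost-simple factor by $1+\hbar$. This deforms $H$ to a flat Hopf algebra $H_\hbar$ over $k[\hbar]/\hbar^2$ \cite[\S29.5]{Lus}. Given a representation $V$, lift its coaction linearly to $H_\hbar$. The failure of coassociativity is $\hbar$ times a cocycle. Its class $o_V\in\Ext^2_{G_q}(V,V)$ is independent of the lift and natural in $V$. Multiplying two lifts in $H_\hbar$ shows that
\[
o_{V\ot W}=o_V\ot W+V\ot o_W.
\]

For $V$ in $\rep(\dG)$, regard $o_V$ as an invariant element of $\Ext^2_{\msc U}(\1,\1)\ot\End_k(V)$. These elements form a natural derivation of the fiber functor. By Tannakian duality they are given by a unique invariant $\eta\in\Ext^2_{\msc U}(\1,\1)\ot\dg$.

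Take $V=\dg$. Over $\mfk u^-$ the class $o_V$ is represented by $\hbar^{-1}(\pi(a)\pi(b)-\pi(ab))$, where $\pi$ is any linear lift of the action to the deformation of $U_q^-$. Choose $\pi$ to be constant on the $F^{(n)}$, and let $a$ and $b$ run over the restricted $\bar F^n$.

The scalar in \eqref{eq:bar} vanishes at $q$ to order exactly $\sum_\gamma\lfloor n_\gamma/l_\gamma\rfloor$. Also $F^{(n)}$ kills $V$ unless $n$ is divisible. So $\pi$ kills every nonconstant monomial $\bar F^n$, except that
\[
\pi(\bar F_\gamma^{l_\gamma})=\hbar c_\gamma F_\gamma^{(l_\gamma)}\quad\text{with }c_\gamma\neq0.
\]
By \eqref{eq:cocycle}, $o_V$ therefore restricts to $\sum_\gamma\xi_\gamma\ot F_\gamma^{(l_\gamma)}$, up to a nonzero scalar in each term. Passing to $\msc B$ only rescales matrix entries, in a weight basis, by nonzero constants. Since $F_\gamma^{(l_\gamma)}$ is a nonzero operator of weight $-\check\gamma$, comparing weights gives the formula. The positive case is the same.
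\end{proof}

Put $S=\Sym(\dg^*)$, with generators in degree $2$. The class $\eta$ gives a $\dG$-equivariant map $S\to\Ext^*_{\msc U}(\1,\1)$, and so tensor actions $s\mapsto s\ot V$ on $\D^b(\msc U)$ and $\D^b(\msc B)$.

Identify $\mfk z$ with the nilradical $\check{\mfk n}$ of the negative Borel $\check{\mfk b}$ by $z_\gamma\mapsto f_\gamma$. The operators of Section \ref{sect:hyp} commute with twists, so they agree with the tensor action on each $\1(\sigma)$. The two actions on $\Ext^*_{\msc B}(V,\bk)$ therefore coincide. Hence the tensor action also has finite $\Ext$ modules on $\msc B$, and it computes $\supp_{\msc B}$. The same holds for the positive Borel.

\subsection{Restriction to the Borel}

Let $s_\gamma\in\dg^*$ be the coordinate function of the positive root space $\dg_{\check\gamma}$. These functions cut out $\check{\mfk b}$. Put $K=\bigotimes_\gamma\1\kos s_\gamma$.

\begin{lemma}\label{lem:verma}
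For each $V\in\D^b(\msc U)$ we have $K\ot V\in\thick(\ind(\res V(\sigma)):\sigma\in P)$.
\end{lemma}

\begin{proof}
By \eqref{eq:proj} it suffices to treat $V=\1$. The $s_\gamma$ are weight vectors, so $K$ lifts to $\D^b(\rep\dot{\mfk u}_q)$. By Lemma \ref{lem:eta} its support over the positive Borel is zero, so it is perfect over $\mfk u^+$. Truncating a projective resolution represents $K$ by a bounded complex of graded modules which are free over $\mfk u^+$.

In such a module, a vector of minimal weight is killed by the augmentation ideal of $\mfk u^-$, and is part of a $\mfk u^+$-basis. So it generates a baby Verma module, with $\mfk u^+$-free quotient. By induction each term of the complex is filtered by baby Verma modules. These map to the objects $\ind(\1(\sigma))$.
\end{proof}

\begin{proposition}\label{prop:nat}
All $\Ext^*_{\msc U}(V,W)$ are finite over $S$. The resulting support satisfies
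\[
\supp(V)\cap\check{\mfk b}=\supp_{\msc B}(\res V)\quad\text{and}\quad\supp(V)\subseteq\N.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:verma} and adjunction, $\Ext^*_{\msc U}(K\ot V,W)$ is finite over $S$ and is supported in $\supp_{\msc B}(\res V)$. Now (S1) gives finiteness, and the inclusion $\supp(V)\cap\check{\mfk b}\subseteq\supp_{\msc B}(\res V)$. The reverse inclusion follows from the map of $S$-algebras $\Ext^*_{\msc U}(V,V)\to\Ext^*_{\msc B}(\res V,\res V)$.

Finally, $\supp(\1)$ is $\dG$-stable and meets $\check{\mfk b}$ inside $\check{\mfk n}$. Every element of $\dg$ is conjugate into $\check{\mfk b}$, so $\supp(\1)\subseteq\N$.
\end{proof}

\subsection{Classification}

\begin{theorem}\label{thm:small}
The statements \eqref{eq:class} hold in $\D^b(\msc U)$.
\end{theorem}

\begin{proof}
We check the hypothesis of Proposition \ref{prop:rays}. Let $0\neq x\in\supp(W)$ and $\supp(V)\subseteq kx$. Translating $V$ and $W$ by an element of $\dG$, we may assume $x\in\check{\mfk n}$. Proposition \ref{prop:nat} and Theorem \ref{thm:borel} give $\res V\in\thick(\res W(\sigma):\sigma\in P)$.

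The $s_\gamma$ vanish on $\supp(V)$. So (S3), Lemma \ref{lem:verma} and \eqref{eq:proj} give
\[
V\in\thick(K\ot V)\subseteq\thick(\ind(\res W(\sigma)):\sigma\in P)\subseteq\langle W\rangle.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:full}
Suppose some $\lambda\in P$ has $q^2(\lambda,\gamma)\neq1$ for all roots $\gamma$. Then $\N_q=\N$. This applies to $\lambda=\rho$ when all $l_\gamma\geq h$.
\end{proposition}

\begin{proof}
The $\Sym(\mfk z^*)$-module $E=\Ext^*_{\mfk u^-}(k,k)$ is finite and weight graded, with Euler character $\prod_\gamma(1-e^\gamma)/(1-e^{\check\gamma})$. Substitute $e^\mu\mapsto q^2(\lambda,\mu)t^{\operatorname{ht}\mu}$. The result has a pole of order $N$ at $t=1$.

Since $q^2(\lambda,L)=1$, the result is also a linear combination of Hilbert series of summands of $E$, one for each parity and each coset of $L$. So $E$ has Krull dimension $N$. Hence $\supp_{\msc B}(\1)=\check{\mfk n}$ and $\N_q=\N$.
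\end{proof}

\section{Thick ideals and projectivity for $G_q$}\label{sect:big}

We now allow any semisimple $G$. The category $\rep(G_q)$ is the direct summand of its simply-connected form on which the weights lie in $X$. We define supports through this inclusion. They are $\dG$-stable.

\subsection{Thick ideals}

\begin{theorem}\label{thm:big}
The statements \eqref{eq:class} hold in $\D^b(\rep G_q)$. Support gives a bijection between thick ideals in $\stab(G_q)$ and nonempty closed $\dG$-stable subsets of $\N_q$.
\end{theorem}

\begin{proof}
The tensor functor $\D^b(\rep G_q)\to\D^b(\msc U)$ is faithful by \eqref{eq:inv}. So it reflects the criterion of Lemma \ref{lem:nil}, and \eqref{eq:class} follows from Theorem \ref{thm:small}. There are finitely many nilpotent orbits, so it remains to realize each nonempty closed $\dG$-stable $Y\subseteq\N_q$ as a support.

Such a $Y$ is a cone. Choose a $\dG$-submodule $E\subseteq\Sym^d(\dg^*)$, with $d\geq1$, which cuts it out. Let $s_1,\dots,s_e$ be a basis of $E$. By \eqref{eq:inv} we get a map $E[-2d]\to\1$ in $\D^b(\rep G_q)$. Its cone $M$ has cohomology $\1$ in degree $0$ and $E$ in degree $2d-1$.

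The braid group acts on $M^{\ot e}$. On cohomology it acts through the symmetric group, since $\Rep(\dG)$ is symmetric. The endomorphisms of $M^{\ot e}$ which vanish on cohomology form a nilpotent ideal. So the symmetrizer lifts to an idempotent, and defines a summand $M'$ with
\[
H^*(M')=\Sym^e(\1\oplus E[1-2d])
\]
in the graded sense.

In $\D^b(\msc U)$ there are maps $\1\kos s_i\to M$, inducing the evident inclusions on cohomology. The composite $\bigotimes_i\1\kos s_i\to M^{\ot e}\to M'$ is an isomorphism on cohomology, where both sides are the exterior algebra on the $s_i$. So $\supp(M')=Y$ by (S1).
\end{proof}

\subsection{A rank one test}

\begin{theorem}\label{thm:rankone}
Let $V\in\rep(G_q)$ and let $\alpha$ be simple. Then $f_\alpha\in\supp(V)$ if and only if $l_\alpha>1$ and $V$ is not free over $k[F_\alpha]/(F_\alpha^{l_\alpha})$. Consequently $V$ is projective if and only if this fails for one simple root with $\check\alpha$ long in each almost-simple factor.
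\end{theorem}

\begin{proof}
Choose the reduced word for $w_0$ to begin with $\alpha$, and put $a=\bar F_\alpha^{l_\alpha}$. By Proposition \ref{prop:nat} and Lemma \ref{lem:hyp}, $f_\alpha\in\supp(V)$ exactly when $V$ has infinite projective dimension over $A/(a)$.

The element $a$ is central up to signs. So $A/(a)$ is an iterated Ore extension of the self-injective algebra $k[\bar F_\alpha]/(a)$. Restriction along an Ore extension preserves and reflects finite projective dimension \cite[\S1.2]{Cou}. This proves the first claim.

By Theorem \ref{thm:big}, $V$ is projective exactly when $\supp(V)\subseteq\{0\}$. The closure of any nonzero nilpotent orbit contains the minimal orbit of some factor, which is the orbit of a long root vector. The second claim follows.
\end{proof}

The length condition is necessary. If $G$ is almost-simple and $\N_q\neq\{0\}$, Theorem \ref{thm:big} provides a non-projective module supported on the closure of the minimal orbit. This module passes the test at every $\alpha$ with $\check\alpha$ short.

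\section{Small quantum groups for general $G$}

For general $G$ let $\msc U(G)\subseteq\msc U$ be the summand with weights in $X$. By Lemma \ref{lem:nil}, \eqref{eq:class} holds for $\msc U(G)$.

The Tannakian center of $\Rep(G_q)$ is the representation category of a finite cover of $\dG$ \cite{N2}. Let $\Sigma$ be the kernel of this cover. Then $\msc U(G)$ is the $\Sigma$-equivariantization of $\rep(u_q)$. By adjunction all $\Ext^*_{u_q}(V,W)$ are finite over $S$, and hence over $R=\Ext^{\rm ev}_{u_q}(k,k)$. In this section supports are taken in $\operatorname{Spec}R$.

\subsection{A connectedness lemma}

For a ray $y$, let $\msc T_y\subseteq\stab(u_q)$ be the ideal of objects supported in $y$.

\begin{lemma}\label{lem:conn}
If ideals $\msc I_1$ and $\msc I_2$ together generate $\msc T_y$, and $\msc I_1\ot\msc I_2=0$, then one of them is zero.
\end{lemma}

\begin{proof}
By rigidity there are no maps between the two ideals. So $\msc T_y=\msc I_1\times\msc I_2$, and projection to $\msc I_1$ is a natural idempotent $e$. Suppose $0\neq V_i\in\msc I_i$ for $i=1,2$. Choose homogeneous $s_1,\dots,s_m$ which cut out $y$ and act as zero on $V_1$ and $V_2$.

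Let $h(U)$ be the graded localization of $\Ext^*(\1,U)$ at $y$. It is a noetherian module, and for $U\in\msc T_y$ it is the space of graded stable maps $\1\to U$. For $j\leq m$ put $K_{n_1,\dots,n_j}=\bigotimes_{i\leq j}\1\kos s_i^{n_i}$. For $j=m$ let $\iota_n:\1\to K_n$ be the natural map. The classes $e\iota_n\in h(K_n)$ are compatible with the transition maps $\1\kos s^n\to\1\kos s$.

For fixed $U$ and $s$, and large $n$, the image of $h(U\kos s^n)\to h(U\kos s)$ lies in the image of $h(U)$. Indeed, the boundary of an element in the image is $s^{n-1}$ times an $s$-power torsion element, and such torsion is bounded. By descending induction on $j$, it follows that $e\iota_{(n_1,\dots,n_j,1,\dots,1)}$ lifts to $h(K_{n_1,\dots,n_j})$ for all $n_1,\dots,n_j$.

Put $\iota=\iota_{(1,\dots,1)}$. The case $j=0$ gives $e\iota=r\iota$, with $r$ in the local ring of $\operatorname{Proj}R$ at $y$. Then $r(1-e)\iota=0=(1-r)e\iota$. One of $r$ and $1-r$ is a unit, so $\iota$ factors through one of the two ideals. Hence $\iota\ot V_1=0$ or $\iota\ot V_2=0$. But both maps are split injective, since the $s_i$ kill $V_1$ and $V_2$. This is a contradiction.
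\end{proof}

\subsection{Conclusions}

\begin{theorem}\label{thm:uq}
For any $G$ and $q$, the statements \eqref{eq:class} hold for cohomological support on $\D^b(\rep u_q)$. Thick ideals in $\stab(u_q)$ correspond to specialization closed subsets of $\operatorname{Proj}R$, and $\operatorname{Proj}R$ is the Balmer spectrum.
\end{theorem}

\begin{proof}
We first show that any nonzero $W\in\msc T_y$ generates $\msc T_y$. Let $V\in\msc T_y$. The equivariant objects $\bigoplus_{g\in\Sigma}gV$ and $\bigoplus_{g\in\Sigma}gW$ have $S$-supports contained in, and equal to, the image of $y$. So \eqref{eq:class} for $\msc U(G)$ gives $V\in\langle gW:g\in\Sigma\rangle$. Tensoring with $K_y$ and using (S3), we find
\begin{equation}\label{eq:orbit}
\msc T_y=\langle gW:g\in\Sigma_y\rangle,
\end{equation}
where $\Sigma_y$ is the stabilizer of $y$.

Choose a largest subset $J\subseteq\Sigma_y$ for which $W'=\bigotimes_{g\in J}gW$ is nonzero. After a translation we may assume $1\in J$. For $g\in\Sigma_y$ we have $gW'\cong W'$ if $gJ=J$, and $W'\ot gW'=0$ otherwise. By \eqref{eq:orbit} for $W'$, Lemma \ref{lem:conn} applies to $\langle W'\rangle$ and $\langle gW':g\in\Sigma_y,\ gJ\neq J\rangle$. Hence $\msc T_y=\langle W'\rangle\subseteq\langle W\rangle$.

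Now let $W$ be any object with $y\subseteq\supp(W)$. Then $K_y\ot W$ is a nonzero object of $\msc T_y$, so $\msc T_y\subseteq\langle W\rangle$. Proposition \ref{prop:rays} gives \eqref{eq:class}. Koszul objects realize every closed subset, so the classification follows. The computation of the spectrum is a formal consequence, as in \cite{NP2}.
\end{proof}

\subsection{Relations with earlier work}\label{sect:history}

Boe, Kujawa and Nakano \cite{BKN} give a classification of thick ideals for the big quantum group at suitable odd orders above $h$. Coulembier \cite{Cou} recently gave a new proof of one of its steps. That step is the equality in Proposition \ref{prop:nat}, at those orders and for modules which lift to $G_q$. Nakano, Vashaw and Yakimov \cite{NVY} treat the small Borel under similar hypotheses, and list the small quantum group as an open problem. Our proofs do not rely on these classifications.

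Drupieski \cite{Dru} found the rank one test at odd orders. The Ore extension argument in Theorem \ref{thm:rankone} is Coulembier's. The cohomology of the small quantum group was computed in \cite{GK}, and at most small odd orders in \cite{BNPP}.

The hypersurface method comes from commutative algebra \cite{AB,Tak}. Its use for quantum groups is due to Negron and Pevtsova \cite{NP1,NP2}, who proved the type $A$ case of Theorem \ref{thm:borel} at odd order. They also proposed the reduction to Borels, and found the role of the Springer resolution \cite{NP3}. De Concini--Kac forms at even orders are developed in \cite{LTV}.

For algebraic groups, a stronger statement than Theorem \ref{thm:gen} is the semiorthogonal decomposition of Samokhin and van der Kallen \cite{SvdK}. Their work suggested ours, and the weight $\theta$ in our induction is taken from Steinberg's basis \cite{St}.

\end{document}
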